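\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\caF}{\mathcal{F}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ol}{\overline}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{A direct proof of the Jantzen Conjecture}
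\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Jantzen filtration of every Verma module is its radical filtration, and that the Jantzen Conjecture holds for every infinitesimal character. The regular case is proved here rather than quoted. An induction inside category $\caO$ determines the signs of the contravariant form on the Jantzen layers. It uses translation functors, the centre of the enveloping algebra and one inequality between Euclidean norms. No geometry, Kazhdan--Lusztig theory or Hodge theory of Soergel bimodules is needed.
\end{abstract}

\maketitle

\section{Introduction}

Fix a complex semisimple Lie algebra $\frg$, with Borel and Cartan subalgebras $\frb\supset\frh$, positive roots $\Phi^+$ and half sum $\rho$. For $\nu\in\frh^*$, write $M(\nu)$ for the Verma module of highest weight $\nu-\rho$ and $L(\nu)$ for its simple quotient. Put $\Phi_\nu^+=\{\alpha\in\Phi^+\mid\langle\nu,\alpha^\vee\rangle\in\bbZ^{>0}\}$.

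\smallskip
\noindent{\bf Jantzen filtration.} The order of vanishing at $t=0$ of the Shapovalov form on $M(\nu+t\rho)$ defines a finite filtration $M(\nu)=M(\nu)^0\supset M(\nu)^1\supset\cdots$. Jantzen \cite{J} showed that $M(\nu)/M(\nu)^1=L(\nu)$ and
\begin{equation}\label{sum}
\sum_{i>0}\ch M(\nu)^i=\sum_{\alpha\in\Phi_\nu^+}\ch M(s_\alpha\nu).
\end{equation}

\noindent{\bf Jantzen Conjecture.} This is the second assertion of the theorem that we prove.

\begin{theorem}\label{main}
Let $\nu\in\frh^*$ be arbitrary.
\begin{itemize}
\item[(1)] $M(\nu)^i=\Rad^iM(\nu)$ for all $i\geq0$.
\item[(2)] If $M(\nu')\subset M(\nu)$ and $r=|\Phi_\nu^+|-|\Phi_{\nu'}^+|$, then $M(\nu')\cap M(\nu)^i=M(\nu')^{i-r}$ for all $i\geq r$.
\end{itemize}
\end{theorem}

Gabber and Joseph \cite{GJ} showed that (2) implies the Kazhdan--Lusztig Conjecture, and Barbasch \cite{Ba} related it to the socle filtration. For regular weights the theorem is due to Beilinson and Bernstein \cite{BB}, who used weights of mixed sheaves. A second proof combines work of Soergel \cite{S2} and K\"ubel \cite{Ku} with the global and local Hodge theory of Soergel bimodules \cite{EW,W}. Xiao \cite{X} obtained the theorem for all weights from the regular case, the rigidity of singular Verma modules \cite{I} and Soergel's equivalence of blocks \cite{S1}.

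Our argument replaces both this reduction and the deep theorems on which it rests. For real weights, including all integral ones, it needs only \eqref{sum} and standard facts about projectives and translation functors, recalled in Section 2. Weights that are not real are reduced to real ones by the deformed version of Soergel's equivalence, which is used nowhere else.

The idea is to prove that the form is definite on the multiplicity space of each simple module in each Jantzen layer, with signs that alternate. If this is known for the higher simple modules, a central element of $U(\frg)$ gives an identity between Euclidean norms. The identity yields (1) for those simple modules. It also shows that certain embeddings of Verma modules are contractions, and this gives the signs for the next simple module.

The signs themselves are known consequences of the earlier theory. They are the local Hodge--Riemann relations of Williamson \cite{W}, and Yee \cite{Y}, following Vogan \cite{V}, computed them assuming the Jantzen Conjecture. Our induction has the same outline as Williamson's, and the lattice in Lemma \ref{wall} goes back to \cite{GJ}. Identity \eqref{lap} is a relative of Kostant's Laplacian formula \cite{Ko} and of the weak Lefschetz substitute in \cite{EW}. The eigenvalue argument in Lemma \ref{contr} is modelled on the Bochner method of Shenfeld and van Handel \cite{SvH}. Translating the filtration to a wall was proposed in \cite{J} and carried out in \cite{X}. What appears to be new is the proof of Proposition \ref{centre} and the estimate in Lemma \ref{contr}. They take the place of Rouquier complexes and of the deformation of Lefschetz operators in \cite{EW,W}.

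Section 2 fixes notation. Section 3 derives the norm identity, and Section 4 determines the signs for regular weights. Theorem \ref{main} is deduced in Section 5.

\section{Preliminaries}

References for the standard facts below are \cite[Chapters 3--5, 7]{H} and, for their deformed versions, \cite[\S2]{F1}.

\subsection{Deformed blocks}
Call $\mu$ \emph{antidominant} if $\Phi_\mu^+=\emptyset$. For such $\mu$, let $W_{[\mu]}$ be the integral Weyl group, with its Bruhat order, length function $\ell$ and identity $1$. Let $X_\mu\subset W_{[\mu]}$ consist of the shortest coset representatives for the stabilizer of $\mu$. Every weight has the form $x\mu$ with $\mu$ antidominant and $x\in X_\mu$. For $x,y\in X_\mu$, the module $L(y\mu)$ occurs in $M(x\mu)$ if and only if $y\leq x$. In that case $M(y\mu)$ embeds in $M(x\mu)$, uniquely up to a scalar. Also $[M(x\mu):L(\mu)]=1$ and $|\Phi^+_{x\mu}|=\ell(x)$.

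Until \S\ref{nonreal} all weights are real, and we work with the split real form of $\frg$. This is harmless, since the simple modules are absolutely simple. Put $R=\bbR[[t]]$ and $\ol M=M/tM$. The \emph{deformed block} of $\mu$ consists of the finitely generated modules in category $\caO$ over $R$, deformed along $t\rho$, whose simple subquotients are among the $L(x\mu)$. It contains the Verma modules $M_x=M(x\mu+t\rho)$ and a projective cover $P_x$ of each $L(x\mu)$. The kernel of $P_x\to M_x$ has a flag with factors $M_z$, $z>x$, of multiplicity $[M(z\mu):L(x\mu)]$. For an $R$-free module $M$, let $M^\vee$ be its contravariant dual over $R$.

\subsection{The centre}
View $p\in Z(\frg)$ as an invariant polynomial on $\frh^*$. It acts on $M_x$ by
\[
p(x\mu+t\rho)=p(\mu)+c(x)t+O(t^2),\qquad c(x)=dp_\mu(x^{-1}\rho).
\]
We call such a $c$ a \emph{central function}. Using an invariant inner product on real weights, put $c_\nu(x)=x\nu\cdot\rho$. The Casimir element gives the central function $c_\mu$. If $\mu$ is regular, then $dp_\mu$ can be prescribed arbitrarily, so every $c_\nu$ is central.

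Suppose that $\nu$ is antidominant and $\nu-\mu$ is integral. If $\beta\in\Phi^+$ is integral and $s_\beta y>y$, then $s_\beta y\nu-y\nu$ is a nonnegative multiple of $\beta$. Hence
\begin{equation}\label{mono}
c_\nu(z)>c_\nu(y)\quad\text{whenever } z>y\text{ and }z\nu\neq y\nu.
\end{equation}

\subsection{Lattices}
A \emph{lattice} is a free $R$-module $V$ of finite rank with a symmetric form $\caF$ of nonzero determinant. Let $V^n\subset\ol V$ be the image of $\{v\mid\caF(v,V)\subset t^nR\}$, and put $\gr_nV=V^n/V^{n+1}$. We use the same notation for modules with a contravariant form, so that $M_x^n=M(x\mu)^n$.

A lattice has an orthogonal basis with $\caF(v,v)=\pm t^n$, and we call $n$ the \emph{level} of the basis vector $v$. The basis vectors of level at least $n$ span $V^n$, and $t^{-n}\caF$ induces a nondegenerate real form on $\gr_nV$. Give $t^kv$ the \emph{degree} $n+2k$, and say that a vector has degree at least $d$ if all its terms do. Vectors of degrees at least $d$ and $d'$ pair to order at least $(d+d')/2$.

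\begin{definition}
A lattice $V$ has \emph{type} $m$ if $\gr_nV=0$ for $n\not\equiv m\pmod 2$, and $(-1)^{(m-n)/2}t^{-n}\caF$ is positive definite on $\gr_nV$ for all other $n$. We write $|\cdot|$ for the resulting Euclidean norm.
\end{definition}

An orthogonal summand of a lattice of type $m$ has type $m$. Multiplying the form by $t+O(t^2)$ turns type $m$ into type $m+1$.

Let $a:V\to V'$ be a map of lattices that has an adjoint $a^*:V'\to V$. A matrix entry of $a$ from level $n$ to level $n'<n$ is divisible by $t^{n-n'}$, because the corresponding entry of $a^*$ lies in $R$. So an entry from level $n$ to any level $n'$ raises degrees by at least $|n-n'|$, and $a(V^n)\subset V'^{\,n}$.

Suppose that $a$ induces zero on every $\gr_n$. Then so does $a^*$. Moreover $a$ raises degrees by at least one and induces maps $a_+:\gr_nV\to\gr_{n+1}V'$. If $V$ and $V'$ have types $m$ and $m'$, let $a_-:\gr_nV\to\gr_{n-1}V'$ be the Euclidean adjoint of $(a^*)_+$.

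\begin{lemma}\label{lead}
In this situation, let $v$ be a real combination of basis vectors of level $n$. Then
\[
\caF(av,av)=\eta\,(-1)^{(m-n)/2}\,t^{n+1}\bigl(|a_-v|^2-|a_+v|^2\bigr)+O(t^{n+2}),
\]
where the sign $\eta$ depends only on $m-m'$.
\end{lemma}

\begin{proof}
Modulo degree $n+2$ we have $av=v_++tv_-$, where $v_\pm$ is a real combination of basis vectors of level $n\pm1$. Clearly $v_+=a_+v$, and pairing with vectors of level $n-1$ gives $v_-=\pm a_-v$. If $m-m'$ is even, both vanish. Otherwise the levels $n-1$ and $n+1$ of $V'$ have opposite signs, and the formula holds with $\eta=(-1)^{(m'-m+1)/2}$.
\end{proof}

\subsection{Self-dual functors}
Let $E=\Hom(P,-)$ with $P$ projective in the deformed block. A \emph{self-duality} of $E$ is a natural perfect pairing $E(M)\times E(M^\vee)\to R$ for $R$-free $M$, symmetric under $M^{\vee\vee}=M$. Taking a weight space is an example. A contravariant form on $M$ then gives a symmetric form on $E(M)$, and natural transformations between self-dual functors have adjoints. Since $M^n$ is the image of the kernel of $M\to M^\vee/t^nM^\vee$, exactness gives $E(M)^n=E(M^n)$. Put $E_y=\Hom(P_y,-)$.

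\begin{lemma}\label{summand}
If $E_y$ occurs exactly once in a self-dual functor $E$, then it is an orthogonal summand of $E$. Each $E_y$ has a self-duality, unique up to isomorphism and sign.
\end{lemma}

\begin{proof}
The finite $R$-algebra $\End(E)$ has semisimple quotient $\prod_z\End E(L(z\mu))$. Taking adjoints respects each factor, because $E(L(z\mu))=\gr_0E(M_z)$. So some self-adjoint $u\in\End(E)$ maps to the identity of the factor $z=y$ and to zero in the others. The complete commutative ring $R[u]$ contains an idempotent with the same property. It is self-adjoint, and its image is $E_y$.

Applied to the weight space functor at the highest weight of $L(y\mu)$, this gives a self-duality of $E_y$. Two self-dualities differ by a self-adjoint unit $u$ of the local ring $\End(E_y)$, and one of $\pm u$ has a square root in $R[u]$.
\end{proof}

Fix a self-duality of each $E_y$. The algebra $A=\End(\bigoplus_yE_y)$ then has an anti-involution $*$ that fixes the projections $e_y$. We identify the deformed block with the finitely generated $A$-modules, so that $e_yM=E_y(M)$. For a contravariant form on $M$, the spaces $e_yM$ are mutually orthogonal and $a^*$ is adjoint to $a\in A$. The flag of $P_x$ shows that
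\begin{equation}\label{std}
M_x=Ae_x\Big/\sum_{z>x}Ae_zAe_x.
\end{equation}

\subsection{Translation functors}\label{trans}
Let $\lambda$ and $\mu$ be antidominant, with $\lambda$ regular and $\lambda-\mu$ integral. The functors $T=T_\lambda^\mu$ and $T'=T_\mu^\lambda$ between the deformed blocks are exact and biadjoint, and they commute with reduction modulo $t$. They commute with duality, since finite-dimensional simple modules have nondegenerate contravariant forms and distinct blocks are orthogonal. So they transport contravariant forms, they commute with $M\mapsto M^n$, and composing with them preserves self-dual functors.

We have $TM_x\cong M(x\mu+t\rho)$. Also $TL(y\lambda)=L(y\mu)$ for $y\in X_\mu$, and $TL(y\lambda)=0$ otherwise. Write $E_y^\mu$ for the functors on the block of $\mu$. Adjunction gives
\begin{equation}\label{ET}
E_y^\mu T\cong E_y\qquad(y\in X_\mu).
\end{equation}
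By Lemma \ref{summand}, we may choose the sign of $E_y^\mu$ so that \eqref{ET} respects the forms.

For a simple reflection $s$ of $W_{[\lambda]}$, we can choose $\mu$ with stabilizer $\{1,s\}$. Then $X_\mu=\{y\mid ys>y\}$. The \emph{wall-crossing functor} $\theta=T'T$ satisfies $\theta M_x\cong\theta M_{xs}$, and for $x<xs$ there is an exact sequence
\begin{equation}\label{ses}
0\to M_{xs}\to\theta M_x\to M_x\to0.
\end{equation}

\section{The centre and the radical filtration}

In this section $\mu$ may be singular. Equip each $M_x$ with a unit multiple of its Shapovalov form. Call a subset $\Gamma\subset X_\mu$ \emph{positive} if it is upward closed and $e_yM_x$ has type $\ell(x)-\ell(y)$ for all $y\in\Gamma$ and $x\in X_\mu$.

\begin{prop}\label{centre}
Let $\Gamma$ be positive. Put $e=\sum_{y\in\Gamma}e_y$ and $B=eAe$, and let $J$ be the Jacobson radical of $B$.
\begin{itemize}
\item[(1)] $eM_x^n=J^ne\ol M_x$ for all $x$ and $n$.
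\item[(2)] Let $y\in\Gamma$, and let $c$ be a central function with $c(z)>c(y)$ for all $z>y$. Then there are finitely many $a_i\in e_{z_i}Je_y$, with $z_i>y$, such that the maps $d_\pm=(a_{i,\pm})_i$ satisfy
\begin{equation}\label{lap}
|d_-v|^2-|d_+v|^2=\bigl(c(x)-c(y)\bigr)|v|^2
\end{equation}
for all $x$, all $n$ and all $v\in\gr_ne_yM_x$.
\end{itemize}
\end{prop}

\begin{proof}
The layer $\gr_neM_x$ is the orthogonal sum of the definite spaces $\gr_ne_zM_x$. Every $B$-submodule is therefore complemented by its orthogonal, so the layer is semisimple and $J$ kills it. Hence $J$ raises degrees on $eM_x$ by at least one.

Fix $y$ and $c$ as in (2), with $c$ given by $p\in Z(\frg)$. Let $\omega=(p-p(y\mu+t\rho))e_y\in e_yAe_y$. It acts on $e_yM_x$ by $(c(x)-c(y))t+O(t^2)$, and it kills $M_y$. By \eqref{std}, it lies in $\sum_{z>y}e_yJe_zJe_y$.

For each $z>y$, choose elements $a_i\in e_zJe_y$ lifting a real basis of
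\[
e_zJe_y/e_z(J^2+tB)e_y,
\]
and put $z_i=z$. Modulo $J^3+tJ$, the element $\omega$ is a real combination $\sum g_{ij}a_i^*a_j$ over pairs with $z_i=z_j$. Now $J^3+tJ$ raises degrees by at least three. So for $v$ as in Lemma \ref{lead},
\[
\caF(\omega v,v)=\sum g_{ij}\caF(a_iv,a_jv)+O(t^{n+2}).
\]
Only the symmetric part of $(g_{ij})$ matters here, and we choose the bases to make it diagonal. Lemma \ref{lead} then gives real numbers $g_i$, independent of $x$ and $n$, with
\begin{equation}\label{lapg}
\sum_ig_i\bigl(|a_{i,-}v|^2-|a_{i,+}v|^2\bigr)=\bigl(c(x)-c(y)\bigr)|v|^2\qquad(v\in\gr_ne_yM_x).
\end{equation}

We prove by upward induction on $x\in\Gamma$ that (1) holds for $x$ and that, for every choice of $y$ and $c$, we have $g_i>0$ whenever $z_i=x$. This suffices: $eM_x=0$ for $x\notin\Gamma$, and (2) follows on rescaling the $a_i$.

Only indices with $z_i\leq x$ contribute to \eqref{lapg}, and those with $z_i<x$ have $g_i>0$ by induction. If $z_i=x$, then $a_{i,+}v=0$, and $a_{i,-}v=0$ unless $n=1$, because $e_xM_x$ lies in level zero.

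Let $n\geq2$ and $y<x$, and take $c=c_\mu$, as we may by \eqref{mono}. Then \eqref{lapg} shows that the $a_{i,-}$ have no common kernel on $\gr_ne_yM_x$. So the images of their adjoints $(a_i^*)_+$ span this space. Letting $y$ vary, we get
\[
eM_x^n=JeM_x^{n-1}+eM_x^{n+1}\qquad(n\geq2).
\]
Also $eM_x^1=Je\ol M_x$, since $e\ol M_x$ is a quotient of $Be_x$ and $eM_x^1$ has codimension one in it. As the filtration is finite, (1) follows for $x$.

Now let $y<x$ and $c$ be as in (2). By (1) and \eqref{std},
\[
\gr_1e_yM_x=e_yJe_x/e_y(J^2+tB)e_x.
\]
The $a_i^*$ with $z_i=x$ form a basis of this space, so the corresponding $a_{i,-}$ form a basis of its dual. Given $j$ with $z_j=x$, choose $v\neq0$ in it that is killed by all the other members of this dual basis. For $z_i<x$ we have $a_{i,-}v\in\gr_0e_{z_i}M_x=0$. Thus \eqref{lapg} reads
\[
g_j|a_{j,-}v|^2=\bigl(c(x)-c(y)\bigr)|v|^2+\sum_{z_i<x}g_i|a_{i,+}v|^2>0,
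\]
and $g_j>0$.
\end{proof}

\section{Contravariant forms under wall-crossing}

Let $\lambda$ be regular and antidominant. The lattice $e_1M_x$ has rank one, and its level is $\ell(x)$ by \eqref{sum}. Choose the sign of the form on $M_x$ so that $e_1M_x$ has a generator $m_x$ with $\caF(m_x,m_x)=t^{\ell(x)}$. Then choose the sign of each $E_y$ so that the form on $e_yM_y$ is positive. The goal of this section is the following result.

\begin{theorem}\label{signs}
For all $x,y\in W_{[\lambda]}$, the lattice $e_yM_x$ has type $\ell(x)-\ell(y)$.
\end{theorem}

Fix a simple reflection $s$, with $\mu$, $T$, $T'$ and $\theta$ as in \S\ref{trans}. Let $x<xs$, and put $M=M_x$ and $M'=M_{xs}$. Let $\iota:\ol M\to\ol{M'}$ be the embedding with $\iota(\ol m_x)=\ol m_{xs}$.

\subsection{The module $\theta M$}

\begin{lemma}\label{wall}
{\rm(1)} There is $\gamma=t+O(t^2)$ with the following property. For $zs>z$, the map $\iota$ lifts to an isomorphism $e_zM\to e_zM'$ that multiplies the form by $\gamma$. Some isomorphism $\theta M\to\theta M'$ also multiplies the form by $\gamma$.

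{\rm(2)} We can identify
\[
\theta M=\{v\oplus t^{-1}w\mid v\in M,\ w\in M',\ \ol w=\iota\ol v\}\subset M\oplus t^{-1}M'
\]
so that its form is $(-u't^{-1}\caF_M)\perp u\caF_{M'}$. Here $u,u'\in R$ satisfy $u(0)=u'(0)\neq0$, and the sign of $u(0)$ is independent of $x$.
\end{lemma}

\begin{proof}
(1) Both $TM$ and $TM'$ are isomorphic to $M(x\mu+t\rho)$, and $T\iota$ is injective. So $T\iota$ is a nonzero scalar and lifts to an isomorphism $TM\to TM'$. Contravariant forms on a Verma module are proportional, so this isomorphism multiplies the form by some $\gamma$. Apply $E_z^\mu$, using \eqref{ET}, and apply $T'$. The case $z=1$ gives $\gamma=t+O(t^2)$.

(2) Let $\Omega$ be the Casimir element, shifted by a constant so that it acts on $M_z$ by $\Omega_z=c_\lambda(z)t+O(t^2)$. By \eqref{mono}, $\Omega_{xs}-\Omega_x$ is $t$ times a unit. After inverting $t$, the eigenspaces of $\Omega$ split \eqref{ses} orthogonally. Since $\Omega-\Omega_x$ maps $\theta M$ into $M'$, we get $\theta M\subset M\oplus t^{-1}M'$.

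This submodule projects onto $M$ with kernel $M'$. It is therefore defined by a condition $\ol w=\iota'\ol v$ for some homomorphism $\iota':\ol M\to\ol{M'}$. If $\iota'=0$, then $L(xs\lambda)$ is a quotient of $T'TM$, which contradicts $TL(xs\lambda)=0$ by adjunction. So after rescaling $\iota'=\iota$. The form has the stated shape for some $u,u'\in R[t^{-1}]$.

The vectors $m_x\oplus t^{-1}m_{xs}$ and $0\oplus m_{xs}$ are a basis of $e_1\theta M$, with Gram matrix
\[
t^{\ell(x)}\begin{pmatrix}(u-u')/t&u\\u&tu\end{pmatrix}.
\]
Every Verma module occurs once in $P_1$ and twice in $\theta P_1$. Hence $\theta P_1\cong P_1^{\oplus2}$ and $E_1\theta\cong E_1^{\oplus2}$. The self-dualities of these two functors differ by an automorphism, so the Gram matrix is $t^{\ell(x)}$ times an element of $GL_2(R)$. The determinant of that element is $-uu'$. Thus $u$ is a unit and $u'\equiv u\pmod t$.

Finally, consider the real form $t^{-\ell(x)}\caF(\Omega\,\cdot,\cdot)\bmod t$ on $e_1\ol{\theta M}$. In the basis above its matrix is
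\[
\operatorname{diag}\bigl(u(0)(c_\lambda(xs)-c_\lambda(x)),\,0\bigr).
\]
On the other hand, under $E_1\theta\cong E_1^{\oplus2}$, both $\Omega$ and the self-duality are given by fixed matrices over the local ring $\End(E_1)$. This ring acts on the line $e_1\ol M_x$ through its residue map, whatever $x$ is. So the real form is independent of $x$ up to isometry. As $c_\lambda(xs)>c_\lambda(x)$, the sign of $u(0)$ is independent of $x$.
\end{proof}

Changing the sign of all the forms produced by $\theta$ if necessary, we assume from now on that $u(0)>0$.

\subsection{The embedding is a contraction}

\begin{lemma}\label{contr}
Let $\Gamma$ be positive and $y\in\Gamma$. Then $\iota$ induces maps $\gr_ne_yM\to\gr_{n+1}e_yM'$. They are isometries if $ys>y$, and they have norm less than $1$ if $ys<y$.
\end{lemma}

\begin{proof}
We have $\iota(e\ol M)\subset eM'^{\,1}$, so $\iota(eM^n)\subset eM'^{\,n+1}$ by Proposition \ref{centre}(1). The case $ys>y$ is Lemma \ref{wall}(1). For $ys<y$ we use downward induction on $y$.

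If $z>y$, then $z\notin\{y,ys\}$, so $c_\mu(z)>c_\mu(y)$ by \eqref{mono}. Also $c_\mu(xs)=c_\mu(x)$. For small $\epsilon>0$, the central function $c=c_{\mu-\epsilon\lambda}$ therefore satisfies
\[
c(z)>c(y)\quad(z>y),\qquad c(xs)<c(x).
\]
Take $d_\pm$ for this $c$ from Proposition \ref{centre}(2). Being a module map, $\iota$ commutes with $a_{i,+}$ and with $(a_i^*)_+$. So $\iota$ commutes with $d_+$, and its Euclidean adjoint $\iota^\dagger$ commutes with $d_-$. On the targets of $d_\pm$, both $\iota$ and $\iota^\dagger$ have norm at most $1$ by induction.

Suppose that $\iota^\dagger\iota v=\kappa v$ with $\kappa\geq1$ and $0\neq v\in\gr_ne_yM$. Put $w=\iota v$, so that $|w|^2=\kappa|v|^2$. Applying \eqref{lap} to $w$ and then to $v$ gives
\begin{align*}
\kappa^2|d_-v|^2=|\iota^\dagger d_-w|^2\leq|d_-w|^2
&=\kappa\bigl(c(xs)-c(y)\bigr)|v|^2+|\iota d_+v|^2\\
&<\kappa\bigl(c(x)-c(y)\bigr)|v|^2+\kappa|d_+v|^2=\kappa|d_-v|^2.
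\end{align*}
This is impossible for $\kappa\geq1$.
\end{proof}

\begin{lemma}\label{glue}
Let $\Gamma$ be positive, and let $y\in\Gamma$ with $ys<y$. Then $e_y\theta M$ has type $\ell(x)-\ell(ys)$, and $e_y\ol{M'}\cap(\theta M)^n=e_yM'^{\,n}$ for all $n$.
\end{lemma}

\begin{proof}
Put $m=\ell(x)-\ell(y)$ and fix orthogonal bases of $V=e_yM$ and $V'=e_yM'$. For each basis vector $v\in V$, of level $n$, lift $\iota\ol v$ to a combination $v'$ of basis vectors of level at least $n+1$. Give $v\oplus t^{-1}v'$ the weight $n-1$. For each basis vector $w\in V'$, let the weight of $0\oplus w$ be the level of $w$. Together these vectors form a basis $(f_i)$ of $e_y\theta M$. Order it by increasing weight $k_i$. All the $k_i$ have the parity of $m+1$.

By Lemma \ref{wall}(2), $\caF(f_i,f_j)=t^{(k_i+k_j)/2}G_{ij}$ with $G_{ij}\in R$. Moreover $G\bmod t$ is $u(0)$ times the Gram matrix of the vectors $v\oplus\iota v$ and $0\oplus w$ in the orthogonal sum of the spaces
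\[
\gr_nV\oplus\gr_{n+1}V',\qquad\text{with quadratic form }(-1)^{(m-n)/2}\bigl(|w|^2-|v|^2\bigr).
\]
In the $n$th summand, the vectors of weight $n-1$ span the graph of $\iota$, and the remaining ones have weight $n+1$. By Lemma \ref{contr}, the graph is definite of sign $-(-1)^{(m-n)/2}$. Its dimension is $\dim\gr_nV$, so by Sylvester's law its orthogonal complement is definite of the opposite sign.

The Gram--Schmidt process for $G$ therefore has unit pivots, and a pivot of weight $k$ has sign $(-1)^{(m+1-k)/2}$. The process replaces $f_j$ by
\[
f_j+\sum_{i<j}r_{ij}\,t^{(k_j-k_i)/2}f_i,\qquad r_{ij}\in R.
\]
We obtain an orthogonal basis with levels $k_j$ and the signs of type $m+1$. Modulo $t$, each $f_j$ has changed only by vectors of its own weight. So $e_y(\theta M)^n$ is spanned by the $\ol f_j$ with $k_j\geq n$, which gives the second assertion.
\end{proof}

\subsection{Proof of Theorem \ref{signs}}
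We show by downward induction on $k$ that $\Gamma_k=\{y\mid\ell(y)\geq k\}$ is positive. If $y$ is the longest element, then $e_yM_x=0$ for $x\neq y$, and $e_yM_y$ has type $0$ by our choice of signs.

Suppose that $\Gamma_k$ is positive and $\ell(z)=k-1$. Choose $s$ with $y=zs>z$. By Lemma \ref{glue}, $E_y\theta(M_x)$ has type $\ell(x)-\ell(z)$ when $x<xs$. By Lemma \ref{wall}(1), the same then holds when $x>xs$.

The functor $E_y\theta$ is represented by $\theta P_y$. By \eqref{ses}, this projective has exactly one Verma factor $M_w$ with $\ell(w)<k$, namely $M_z$. So it contains $P_z$ exactly once. By Lemma \ref{summand}, $E_z$ is an orthogonal summand of $E_y\theta$, up to the sign of its self-duality. Evaluating at $M_z$ shows that this sign is positive. Hence $e_zM_x$ has type $\ell(x)-\ell(z)$ for all $x$. \qed

\section{The Jantzen Conjecture for all weights}

\subsection{Regular weights}
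Keep the notation of Section 4, and let $J$ be the radical of $A$. By Theorem \ref{signs}, the whole of $W_{[\lambda]}$ is positive. So Proposition \ref{centre}(1) gives Theorem \ref{main}(1) for regular real weights. For part (2) we identify the socle filtration.

\begin{prop}\label{socle}
If $v\in M_x^n\setminus M_x^{n+1}$, then $n\leq\ell(x)$ and $\ol m_x\in J^{\ell(x)-n}v$. Consequently
\[
M_x^n=\{v\in\ol M_x\mid J^{\ell(x)+1-n}v=0\}\qquad(0\leq n\leq\ell(x)+1).
\]
\end{prop}

\begin{proof}
The second assertion follows from the first and from $JM_x^n\subset M_x^{n+1}$. The first is clear for $x=1$, since $M(\lambda)$ is simple. Assume it for $M=M_x$, let $xs>x$, and take $v\in M'^{\,n}\setminus M'^{\,n+1}$ with $M'=M_{xs}$. We may suppose that $v=e_yv$ for some $y$.

If $ys>y$, then $v=\iota v_0$ with $v_0\in M^{n-1}\setminus M^n$, by Lemma \ref{wall}(1). The claim for $v$ follows from the claim for $v_0$.

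Let $ys<y$. By Lemma \ref{glue}, $v$ has nonzero image in $\gr_n\theta M=T'T\gr_nM$. By adjunction, $T$ does not kill the submodule generated by this image. So there are $z$ with $zs>z$ and $a\in e_zAe_y\subset J$ such that $av\notin(\theta M)^{n+1}$.

However, $e_zM'^{\,n+2}=\iota(e_zM^{n+1})$ is contained in $(\theta M)^{n+1}$. Indeed, if $w\in M$ and $\caF(w,M)\subset t^{n+1}R$, then $tw\oplus0$ pairs with $\theta M$ into $t^{n+1}R$, and it reduces to $-\iota\ol w$ modulo $t\theta M$. Therefore $av\in M'^{\,n+1}\setminus M'^{\,n+2}$, and the first case applies to $av$.
\end{proof}

Now let $x\leq w$ and $r=\ell(w)-\ell(x)$. Then
\begin{equation}\label{reg}
M(x\lambda)\cap M(w\lambda)^i=M(x\lambda)^{i-r}\qquad(i\geq r).
\end{equation}
For $i\leq\ell(w)+1$, both sides consist of the vectors of $\ol M_x$ killed by $J^{\ell(w)+1-i}$. For larger $i$ both are zero. This is Theorem \ref{main}(2) for regular real weights.

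\subsection{Singular weights}
Let $\mu$ be any real antidominant weight. Put $\lambda=\mu-2\rho$, which is regular and antidominant, and let $T=T_\lambda^\mu$. For $x\in X_\mu$, give $M(x\mu+t\rho)\cong TM_x$ the translated form. By \eqref{ET} and Theorem \ref{signs}, $E_y^\mu(TM_x)\cong e_yM_x$ has type $\ell(x)-\ell(y)$ for all $y\in X_\mu$. The case $y=x$ shows that the translated form is a unit multiple of the Shapovalov form.

Thus $X_\mu$ is positive, and Proposition \ref{centre}(1) gives Theorem \ref{main}(1) for $x\mu$. Moreover $T(M(x\lambda)^n)=M(x\mu)^n$. An exact functor preserves embeddings and intersections, so applying $T$ to \eqref{reg} for $x\leq w$ in $X_\mu$ gives Theorem \ref{main}(2).

\subsection{Weights that are not real}\label{nonreal}
Let $\mu$ be any antidominant weight, and work over $\bbC[[t]]$. Choose an injective $\bbQ$-linear map $\varphi:\bbC\to\bbR$ with $\varphi(1)=1$. Define a real weight $\mu'$ by $\langle\mu',\alpha^\vee\rangle=\varphi(\langle\mu,\alpha^\vee\rangle)$. Then $\mu$ and $\mu'$ have the same integral roots and take the same values on their coroots.

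We use the deformed form of Soergel's equivalence, which is the main theorem of \cite{F2}. Over the local ring of $\frh^*$ at $0$, the modules with a Verma flag in a deformed block form an exact category that is determined by the moment graph of the block. The projective cover indexed by $x$ corresponds to the Braden--MacPherson sheaf of $x$. The graph has vertex set $X_\mu$, and each integral root $\beta$ labels the edges joining the cosets of $x$ and $s_\beta x$. So the graph is the same for $\mu$ and $\mu'$.

Homomorphisms between projectives commute with base change \cite[\S2.2]{F1}. Restricting to the line $\bbC\rho$, we see that the $\bbC[[t]]$-algebras $A$ for $\mu$ and $\mu'$ are isomorphic, compatibly with the idempotents $e_x$. By \eqref{std}, this isomorphism matches the Verma modules, and hence their radical filtrations and embeddings.

It also matches the Jantzen filtrations. By contravariance, $\caF(v,M_x)\subset(t^n)$ means that the submodule generated by $v$ has its highest weight space inside $t^nM_x$. That is the condition $e_xAv\subset t^nM_x$. Theorem \ref{main} for the weights $x\mu$ therefore follows from the theorem for the weights $x\mu'$, and the proof is complete. \qed

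\begin{remark}
Together with \cite{GJ}, the argument gives a proof of the Kazhdan--Lusztig Conjecture. The supplement on parabolic Verma modules in \cite[\S5]{X} concerns a different deformation and is not treated here.
\end{remark}

\end{document}
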